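# The Porous Medium Equation with Nonlocal Pressure: Regularity and Shocks for Nonlinear Mobility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decide when bounded solutions of
$$\partial_t u=\nabla\cdot\big(u^{m-1}\nabla(-\Delta)^{-s}u\big)\quad\text{in }\mathbb R^N\times(0,\infty),\qquad m>1,\ 0<s<1,$$
are Hölder continuous. For $m=2$ this is known to hold for every $s$. For $m\ne2$ we show that the answer changes at $s=1/2$. If $s<1/2$, the solutions obtained by vanishing viscosity are Hölder continuous. If $s=1/2$ and the data have compact support, they are Hölder continuous for $m<2$ and are not for $m>2$. If $s>1/2$, smooth data produce discontinuities for every $m\neq 2$. We also prove infinite speed of propagation for $1<m<2$ in every dimension, with the exact decay at infinity.

## 1. Introduction and main results

### 1.1 The Problem

We study the continuity of nonnegative solutions of
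$$\partial_tu=\nabla\cdot(u^{m-1}\nabla p),\quad p=(-\Delta)^{-s}u\quad\text{in }\mathbb R^N\times(0,\infty),\qquad u(\cdot,0)=u_0.\tag{P}$$
Here $u$ is a density, $p$ is its pressure and $u^{m-1}$ is the mobility. Throughout, $N\ge1$, $m>1$, $0<s<1$, and $u_0\in L^1\cap L^\infty(\mathbb R^N)$ is nonnegative and nontrivial. The diffusion in (P) has order
$$\alpha:=2-2s\in(0,2).$$

**Historical perspective.** The case $m=2$ was studied by Biler, Karch and Monneau [BKM] on the line and by Caffarelli and Vázquez [CV1] in $\mathbb R^N$. Its Hölder regularity was proved by Caffarelli, Soria and Vázquez [CSV] for $s\ne1/2$, and in [CV2] for $s=1/2$.

General $m$ was introduced by Stan, del Teso and Vázquez [STV1, STV2]. They constructed weak solutions and proved finite propagation for $m\ge2$. For $m<2$ they proved infinite propagation when $N=1$, and positive selfsimilar solutions in higher dimension appear in [STV3]. These works leave two questions open: the continuity of solutions for $m\neq2$, and infinite propagation for general data when $N\ge2$. To our knowledge neither has been settled.

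**Preliminaries of our problem.** Our starting point is an idea that Llorca and Vázquez [LV] use for the fractional Stefan problem. When the diffusion has order below one, the nonlocal term gains regularity from a bound on the solution. It can then be treated as a known coefficient in a first order equation. At order exactly one the gain is replaced by a logarithmic loss.

In (P) this coefficient is the velocity $-\nabla p$, and order below one means $s>1/2$. In [LV] the first order part is linear, and the gain yields smoothness. Here the first order part is a conservation law whose flux is a multiple of $u^{m-1}$. For $m\neq2$ this flux is nonlinear, and the same gain yields shocks.

### 1.2 Main Results

Weak solutions are defined in Section 2 and are always bounded. Their uniqueness is not known in general. We therefore prove the positive results for *limit solutions*, the weak solutions obtained by the vanishing viscosity procedure of Section 3. These exist for all our data. Continuity always refers to a suitable representative.

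**Regularity in the subcritical case.**

**Theorem 1.1.** *Let $0<s<1/2$ and $m>1$. There are $\gamma,C>0$, depending only on $N,s,m$, such that every limit solution satisfies, for $0<t\le t_0$ and $x,x_0\in\mathbb R^N$,*
$$|u(x,t)-u(x_0,t_0)|\le C\|u_0\|_\infty\Big(\frac{|x-x_0|^\alpha}{\|u_0\|_\infty^{m-1}\,t_0}+\frac{t_0-t}{t_0}\Big)^{\gamma}.$$

**Critical and supercritical cases.** At $s=1/2$ the answer depends on $m$.

**Theorem 1.2.** *Let $s=1/2$, let $u_0$ have compact support, and let $u$ be a limit solution.*

*a) If $1<m<2$, then $u$ is locally Hölder continuous in $\mathbb R^N\times(0,\infty)$.*

*b) If $m>2$, there is no $t_0>0$ such that $u$ is locally Hölder continuous in $\mathbb R^N\times[t_0,\infty)$.*

Beyond $s=1/2$, even continuity fails.

**Theorem 1.3.** *Let $1/2<s<1$.*

*a) If $m>2$ and $u_0$ has compact support, then no weak solution is continuous in $\mathbb R^N\times[t_0,\infty)$, for any $t_0>0$.*

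*b) If $m\ne2$ and $T>0$, there is a radial $u_0\in C_c^\infty(\mathbb R^N)$ such that no radial weak solution with $\|u(t)\|_1\le\|u_0\|_1$ and $\|u(t)\|_\infty\le\|u_0\|_\infty$ is continuous in $\mathbb R^N\times(0,T)$. This includes every limit solution.*

Thus, for $m\ne2$, the Hölder theorem holds for all compactly supported data **if and only if $s<1/2$, or $s=1/2$ and $m<2$.**

**Propagation.** Theorem 1.2 a) uses the next result, which answers the second question. We write $\langle x\rangle=(1+|x|^2)^{1/2}$.

**Theorem 1.4.** *Let $1<m<2$, $0<s<1$, and let $u_0$ have compact support. Put $q=(N+2-2s)/(2-m)$. For every $T>0$ there are $c,C>0$ such that every limit solution satisfies*
$$c\,t^{\frac1{2-m}}\langle x\rangle^{-q}\le u(x,t)\le C\langle x\rangle^{-q}\qquad\text{a.e. in }\mathbb R^N\times(0,T).$$

**Structure of the work.** Sections 2 and 3 contain the preliminaries and the regularized problem. Theorems 1.1, 1.4, 1.2 and 1.3 are proved, in this order, in Sections 4 to 7. Section 8 lists open problems.

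**Comment on related results.** The variant of (P) with linear mobility and nonlinear pressure [BIK] has Hölder continuous solutions [ITV]. At the endpoint $s=1$ there is no diffusion, and shocks and positivity were studied in [CGV1, CGV2, CE]. Shocks for the Burgers equation with diffusion of order below one go back to [ADV, KNS]. Regularity under logarithmically weakened diffusion is treated in [DKSV].

Several of our tools are borrowed. Contact arguments for (P) come from [CV1]. Barriers whose height solves an ODE are due to Silvestre [Sil]. Section 4 also uses De Giorgi's iteration, nonlocal tail conditions as in [CCV], and intrinsic scaling [DiB]. Section 7.2 uses the time reversibility of $C^1$ solutions of Hamilton–Jacobi equations, as in [BCJS].

## 2. Notation and preliminaries

Let $K(z)=c_{N,\alpha}|z|^{-N-\alpha}$ be the kernel of $(-\Delta)^{\alpha/2}$. Set
$$\mathcal Lf(x)=\int (f(x+z)-f(x))K(z)\,dz,\qquad \mathcal Gf(x)=\frac1\alpha\int(f(x+z)-f(x))\,z\,K(z)\,dz.$$
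Such integrals are understood as limits over $\varepsilon<|z|<1/\varepsilon$. The symbols of $\mathcal L$ and $\mathcal G$ are $-|\xi|^\alpha$ and $i\xi|\xi|^{-2s}$. Hence $\nabla p=\mathcal Gu$ and $\nabla\cdot\mathcal G=\mathcal L$. For smooth $v$ and $a$ it follows that
$$\nabla\cdot(a(v)\mathcal Gv)(x)=\int(v(x+z)-v(x))\Big(a(v(x))+\frac{a'(v(x))}{\alpha}\nabla v(x)\cdot z\Big)K(z)\,dz.\tag{2.1}$$
We call the second factor the *weight*.

**Definition 2.1.** A *weak solution* is a function $0\le u\in L^\infty(0,\infty;L^1\cap L^\infty)$ with the following properties:

- $\mathcal Gu$ exists a.e. on $\{u>0\}$;
- the flux $u^{m-1}\mathcal Gu$, set to zero on $\{u=0\}$, belongs to $L^1_{\rm loc}(\mathbb R^N\times[0,\infty))$;
- (P) holds against test functions in $C_c^\infty(\mathbb R^N\times[0,\infty))$.

We always take the representative that is weakly continuous in time. The next lemma is our version of the gain of regularity in [LV, Section 5].

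**Lemma 2.2.** *Let $s>1/2$ and let $u$ be a weak solution with $\|u(t)\|_1+\|u(t)\|_\infty\le A$. Then, with $C=C(N,s,m,A)$,*
$$|\mathcal Gu|\le C,\qquad|\mathcal Gu(x,t)-\mathcal Gu(y,\tau)|\le C(|x-y|+|t-\tau|)^{1-\alpha}\quad(t,\tau\ge0).$$

*Proof.* Since $\alpha<1$, the kernel $zK(z)$ is integrable near $0$ and bounded away from it. This gives the first bound, so the flux is bounded too.

Split the kernel as $k_1+k_2$ with a smooth cutoff at radius $\varrho$. Then $\|k_1\|_1\le C\varrho^{1-\alpha}$ and $\|\nabla k_2\|_1\le C\varrho^{-\alpha}$. The function $k_2*u$ is Lipschitz in $x$ with constant $C\varrho^{-\alpha}$. The same holds in $t$, as we see by testing (P) with translates of $k_2$. (A cutoff at radius $R$ produces an error $O(R^{-\alpha})$.) Take $\varrho=|x-y|+|t-\tau|$. ∎

**Lemma 2.3.** *Let $u$ be a weak solution with $u(t_1)=0$ outside $B_R$. Suppose that $|u^{m-1}\mathcal Gu|\le\lambda u$ for $|x|>R$ and $t_1<t<t_2$. Then $u(t)=0$ outside $B_{R+\lambda(t-t_1)}$ for $t_1\le t\le t_2$.*

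*Proof.* Let $\chi$ be smooth, bounded and nondecreasing, with bounded derivative, and vanishing exactly on $(-\infty,R]$. Put $\psi=\chi(|x|-\lambda(t-t_1))$. This test function is admissible, because $u$ and the flux are integrable on its support. We get $\frac d{dt}\int u\psi\le\int u(-\lambda+\lambda)\chi'=0$. ∎

We use two standard inequalities. The first is proved in [BV, Lemma 2.1], and the second is the Gagliardo–Nirenberg inequality:
$$|\mathcal L\langle x\rangle^{-N-\alpha}|\le C\langle x\rangle^{-N-\alpha},\qquad\int|f|^{2+2\alpha/N}\le C\|f\|_2^{2\alpha/N}\|f\|_{\dot H^{\alpha/2}}^2.\tag{2.2}$$

## 3. Regularized problem

For $0<\delta<1$, let $u_0^\delta$ be a radial mollification of $u_0$ at scale $\delta$. Consider
$$\partial_tu=\delta\Delta u+\nabla\cdot(u^{m-1}\mathcal Gu),\qquad u(\cdot,0)=u_0^\delta+\delta.\tag{P$_\delta$}$$
We denote the solution by $u^\delta$ and write $w=u^\delta-\delta$.

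### 3.1 Existence and convergence

**Proposition 3.1.** *Problem (P$_\delta$) has a global smooth solution, which is radial if $u_0$ is. It satisfies $0\le w\le\|u_0\|_\infty$ and $\int w(t)=\|u_0\|_1$. Moreover, $w\to0$ as $|x|\to\infty$, locally uniformly in $t$. Along a sequence $\delta\to0$, $u^\delta$ converges a.e., and every such limit is a weak solution of (P).*

These limits are the *limit solutions*.

*Proof. Step 1: existence.* Choose a smooth $b>-\delta^{m-1}$, bounded with all its derivatives, that equals $(\delta+w)^{m-1}-\delta^{m-1}$ on $[0,\|u_0\|_\infty]$. We solve
$$w_t=\delta\Delta w+\delta^{m-1}\mathcal Lw+\nabla\cdot(b(w)\mathcal Gw)$$
by Duhamel's formula in $X=L^1\cap C_b^\lambda$, where $(\alpha-1)_+<\lambda<1$. We have $\|\mathcal Gw\|_\infty\le C\|w\|_X$. The linear semigroup $S(t)$ satisfies $\|\nabla S(t)f\|_X\le C_\delta t^{-(1+\lambda)/2}\|f\|_{L^1\cap L^\infty}$ for $t\le1$.

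The contraction principle gives a unique local solution. The usual bootstrap puts all its derivatives in $L^1\cap L^\infty$. The gradient vanishes at spatial extrema, so the maximum principle gives $0\le w\le\|u_0\|_\infty$. The mass is conserved. With these bounds the Duhamel estimate is linear in $\|w\|_X$, so the solution is global.

*Step 2: energy.* Multiply the equation by $w$ and use $(b^m-a^m)(b-a)\ge\max(a,b)^{m-1}(b-a)^2$ for $a,b\geq0$. For $u=u^\delta$ we obtain
$$\int_0^\infty\!\!\iint\max\{u(x),u(x+z)\}^{m-1}|u(x+z)-u(x)|^2K(z)\,dz\,dx\,dt\le m\|u_0\|_2^2.\tag{3.1}$$
By Cauchy–Schwarz, the part of the flux coming from $|z|<\varepsilon$ has $L^2_{x,t}$ norm at most $C\varepsilon^{1-\alpha/2}$. The remaining part is bounded by $C_\varepsilon$.

*Step 3: limit.* By Step 2, $\partial_tu^\delta$ is bounded in $L^2_{\rm loc}H^{-2}_{\rm loc}$. By (3.1), $u^\delta$ is bounded in $L^{m+1}_{\rm loc}W^{\alpha/(m+1),m+1}_{\rm loc}$. The Aubin–Lions–Simon lemma [Sim] gives an a.e. convergent sequence.

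The limit satisfies (3.1) by Fatou's lemma, so its flux is defined. The part of the flux from $|z|>\varepsilon$ converges, since $\|w\|_1$ is bounded and $|z|K(z)\to0$ at infinity. The rest is uniformly small. ∎

### 3.2 An inequality at contact points

For $u=u^\delta$, formula (2.1) reads
$$u_t=\delta\Delta u+u^{m-1}I,\qquad I=\int(u(x+z)-u(x))(1+\mathbf e\cdot z)K\,dz,\qquad \mathbf e=\frac{m-1}\alpha\frac{\nabla u(x)}{u(x)}.\tag{3.2}$$

**Lemma 3.2.** *Suppose that $u(\cdot,t)\le\phi\in C^{1,1}$ in $B_\ell(x)$, with equality at $x$, and that $\ell|\mathbf e|\le1$. Put $D=\|D^2\phi\|_{L^\infty(B_\ell(x))}+|\mathbf e||\nabla\phi(x)|$. Then at $(x,t)$*
$$u_t\le C\delta D+\phi^{m-1}\Big(CD\ell^{2-\alpha}+\int_{|z|>\ell}w(x+z)(1+|\mathbf e||z|)K\,dz\Big).$$

*Proof.* For $|z|<\ell$ the weight is nonnegative. There we replace $u$ by $\phi$ and use Taylor's formula. For $|z|>\ell$ we write $u(x+z)-u(x)=w(x+z)-w(x)$. The term with $w(x)\ge0$ is nonpositive, because $zK$ is odd. ∎

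## 4. Subcritical case. Hölder regularity

In this section $1<\alpha<2$. Put $\sigma=(\alpha-1)/2$ and $g=\eta\langle x\rangle^\sigma$, where $0<\eta\le1/8$. We consider smooth bounded solutions in $\mathbb R^N\times[-1,0]$ of
$$v_t=\kappa\Delta v+\nabla\cdot(a(v)\mathcal Gv),\qquad a(v)=(1-\epsilon+\epsilon v)^{m-1},\qquad -g\le v\le1+g.\tag{4.1}$$
Here $0\le\kappa\le1$, $0<\epsilon\le1$ and $1-\epsilon+\epsilon v>0$. The function $a$ is increasing. On $[1/8,2]$ it satisfies $c\le a\le C$ and $|a'|\le C$. The constants $c,C$ depend only on $N,s,m$.

### 4.1 Improving the lower bound

**Lemma 4.1.** *There is $\nu=\nu(N,s,m)>0$ with the following property. If $|\{v<1/2\}\cap(B_1\times(-1,0))|\le\nu$, then $v\ge1/4$ in $B_{1/2}\times[-1/2,0]$.*

*Proof.* Let $k_j=\frac14+2^{-j-2}$, $R_j=\frac12+2^{-j-1}$ and $Q_j=B_{R_j}\times(-R_j,0)$. Fix $j$, and put $k=k_j$ and $\ell=2^{-j-3}$. Take a cutoff $\zeta$ that equals $1$ on $Q_{j+1}$ and vanishes for $|x|\ge R_j-\ell$ and at $t=-R_j$. Put $\psi=\zeta^2$ and $A=\{v(\cdot,t)<k\}\cap B_{R_j}$. An *error* is a term bounded by $C^{j+1}|A|$.

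*Step 1: testing.* Let $f(v)=\int_{\min(v,k)}^ka$. Multiply (4.1) by $-\psi(k-v)_+$ and integrate by parts. Up to errors,
$$\frac12\frac d{dt}\int\psi(k-v)_+^2\le-\int f(v)(\psi\mathcal Lv+\nabla\psi\cdot\mathcal Gv)+\int a(v)(k-v)_+\nabla\psi\cdot\mathcal Gv.\tag{4.2}$$
The contributions of $|z|>\ell$ to $\mathcal Lv$ and $\mathcal Gv$ give errors, because $\sigma<\alpha-1$. From now on $|z|<\ell$ and $y=x+z$, so both points lie in $B_{R_j}$.

*Step 2: the first term.* Let $F'=f$ with $F(k)=0$. Taylor's formula gives
$$f(v(x))(v(y)-v(x))=F(v(y))-F(v(x))+\mathcal R,\qquad\mathcal R=\int_J|v(y)-r|\,a(r)\mathbf 1_{\{r<k\}}\,dr,$$
where $J$ is the interval between $v(x)$ and $v(y)$. In the terms containing $F$ we move the differences onto $\psi$. They are then at most $C\|D^2\psi\|_\infty\int_{B_{R_j}}|F(v)|$, which is an error.

Next, $0\le\mathcal R\le C(\mathbf 1_A(x)+\mathbf 1_A(y))$ and
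$$\psi+\tfrac1\alpha\nabla\psi\cdot z\ge\tfrac12\zeta^2-C|\nabla\zeta|^2|z|^2.$$
So, up to errors, the first term on the right of (4.2) is at most $-\frac12\iint_{|z|<\ell}\zeta(x)^2\mathcal RK$.

*Step 3: the second term.* Put $d=|v(y)-v(x)|$ and $h=\min\{(k-v)_+,1/8\}$. We claim that
$$\mathcal R\ge c\,a(v(x))(k-v(x))_+d^2,\qquad\mathcal R\ge c\,(h(x)-h(y))^2.\tag{4.3}$$
For the first bound we may assume $v(x)<k$. If $v(y)>v(x)$, then $\mathcal R\ge\frac12a(v(x))\,d\min\{d,k-v(x)\}$. If $v(y)<v(x)$, then $a\ge2^{1-m}a(v(x))$ on the upper half of $J$. Both cases give the bound, since $v$ is bounded in $B_1$. The second bound holds because $a\ge c$ on $J\cap[k-\frac18,k]$, an interval of length $|h(x)-h(y)|$.

By the first bound and Young's inequality, the last term of (4.2) is at most $\frac14\iint_{|z|<\ell}\zeta(x)^2\mathcal RK$ plus an error.

*Step 4: iteration.* We have $\zeta h(x)-\zeta h(y)=\zeta(x)(h(x)-h(y))+h(y)(\zeta(x)-\zeta(y))$. Integrating in time and using the second bound in (4.3), we get
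$$\sup_t\|\zeta h\|_2^2+\int\|\zeta h\|^2_{\dot H^{\alpha/2}}\,dt\le C^{j+1}Y_j,\qquad Y_j=|\{v<k_j\}\cap Q_j|.$$
Now $h\ge2^{-j-3}$ on $\{v<k_{j+1}\}$. Hence (2.2) gives $Y_{j+1}\le C^{j+1}Y_j^{1+\alpha/N}$, and $Y_j\to0$ if $Y_0$ is small. ∎

### 4.2 Improving the upper bound

Fix $\nu$ from Lemma 4.1, and put $\nu'=\min\{1/2,\nu/(2|B_1|)\}$.

**Lemma 4.2.** *There is $\theta=\theta(N,s,m)\in(0,1/4]$ with the following property. If $\eta\le\theta/8$ and $|\{v<1/2\}\cap(B_1\times(-1,0))|>\nu$, then $v\le1-\theta$ in $B_1\times[-\nu',0]$.*

*Proof.* Let $b=\langle x\rangle^{-N-\alpha}$ and $\mu(t)=\int_{B_1}(\frac34-v)_+dx$. Define
$$\phi=1+2g-y(t)b,\qquad y'=c_0\mu-C_0y,\qquad y(-1)=0.$$
Then $0\le y\le Cc_0$, which is at most $1/4$ for small $c_0$. We claim that $v<\phi$.

A contact requires $g\le yb$. So, if the claim fails, there is a first contact point $(x,t)$. At that point $y>0$, $\eta\le g(x)\le yb(x)$ and $v\in[3/4,3/2]$. By (2.2),
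$$|\nabla\phi|+|\Delta\phi|+|\mathcal L\phi|\le Cyb(x),\qquad|\mathcal G\phi|\le C.$$

Insert $v=\phi-(\phi-v)$ in (2.1). The part with $\phi$ is at most $Cyb(x)$. The weight is at least $c-Cyb(x)|z|$, and we consider two regions.

- For $|z|\le2\langle x\rangle$ the weight is at least $c/2$ if $c_0$ is small, and $K(z)\ge cb(x)$. This region contains $B_1-x$, and $\phi-v\ge(\frac34-v)_+$.
- For $|z|>2\langle x\rangle$ we have $0\le(\phi-v)(x+z)\le C|z|^\sigma$. This region contributes at most $Cyb(x)$.

Hence, with $c_1,C_1$ independent of $c_0,C_0$,
$$(C_0y-c_0\mu)b=\phi_t\le v_t\le(C_1y-c_1\mu)b.$$
This is false if $C_0=C_1+1$ and $c_0\le c_1$. The claim follows.

Finally, $\int_{-1}^{-\nu'}\mu\ge\nu/8$, so $y\ge c\nu$ on $[-\nu',0]$. Thus $v\le1+4\eta-c'\nu$ in $B_1\times[-\nu',0]$. Take $\theta=\min\{1/4,c'\nu/2\}$. ∎

### 4.3 Proof of Theorem 1.1

Fix $\eta=\theta/8$. The two lemmas show that every solution of (4.1) has oscillation at most $1-\theta/2$ in $Q^*=B_{1/2}\times[-\nu',0]$.

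Fix $(x_0,t_0)$ and let $\delta\le\|u_0\|_\infty$. With a small $\rho$ to be chosen, put
$$\omega_j=2\|u_0\|_\infty(1-\theta/2)^j,\qquad r_j=\rho^j(t_0\omega_0^{m-1})^{1/\alpha}.$$
We construct numbers $\mu_j\in[0,\omega_0]$ such that
$$v_j(x,t)=\frac{u^\delta(x_0+r_jx,\,t_0+T_jt)-\mu_j}{\omega_j},\qquad M_j=\mu_j+\omega_j,\quad T_j=r_j^\alpha M_j^{1-m},$$
satisfies $-g\le v_j\le1+g$ in $\mathbb R^N\times[-1,0]$. For $j=0$ we take $\mu_0=0$.

The function $v_j$ solves the equation in (4.1) with $\epsilon=\omega_j/M_j$ and $\kappa\le\delta r_j^{\alpha-2}\omega_j^{1-m}$. So $\kappa\le1$ for $j\le j(\delta)$, where $j(\delta)\to\infty$ as $\delta\to0$.

For such $j$, let $\mu_{j+1}=\mu_j+\omega_j\inf_{Q^*}v_j$, which is a value of $u^\delta$. Then $M_{j+1}\ge M_j-(2\eta+\theta/2)\omega_j\ge M_j/2$. Hence $T_{j+1}\le2^{m-1}\rho^\alpha T_j\le\nu'T_j$ for small $\rho$.

For $|\rho x|\le1/2$ we have $0\le v_{j+1}\le1$. For $|\rho x|>1/2$ we have $|v_{j+1}|\le C|\rho x|^\sigma\le g(x)$ if $\rho$ is small. This completes the induction.

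Since $T_j\ge2^{1-m}\rho^{j\alpha}t_0$, the oscillation of $u^\delta$ in $B_{r_j}(x_0)\times[t_0-2^{1-m}\rho^{j\alpha}t_0,t_0]$ is at most $2\omega_j$ for $j\le j(\delta)$. Letting $\delta\to0$ proves the theorem, with $\rho^{\alpha\gamma}=1-\theta/2$. ∎

## 5. Tail behaviour at spatial infinity

Theorem 1.4 follows by letting $\delta\to0$ in the next result.

**Proposition 5.1.** *Under the assumptions of Theorem 1.4 there are $c,C>0$, independent of $\delta$, such that for $0\le t\le T$*
$$c\,t\,\langle x\rangle^{-N-\alpha}\le(u^\delta)^{2-m}\le\delta^{2-m}+C\langle x\rangle^{-N-\alpha}.$$

*Proof. Step 1: upper bound.* For $\delta'\in(\delta,2\delta)$ define $\phi$ by
$$\phi^{2-m}=(\delta')^{2-m}+\Psi,\qquad \Psi=A_0e^{\Lambda t}\langle x\rangle^{-N-\alpha}.$$
Take $A_0\ge1$ so large that $\phi>u^\delta$ at $t=0$. The same inequality holds near spatial infinity.

At a first contact we have $\phi\le\|u_0\|_\infty+1$ and $|\mathbf e|\le C/\langle x\rangle$. Apply Lemma 3.2 with $\ell=c\langle x\rangle$ and $c$ small. Then $D\le C\phi^{m-1}\Psi\langle x\rangle^{-2}$, and the integral over $|z|>\ell$ is at most $C\|u_0\|_1\langle x\rangle^{-N-\alpha}$. So $u_t\le C\phi^{m-1}\Psi$, with $C$ independent of $\Lambda$.

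But $\phi_t=\frac\Lambda{2-m}\phi^{m-1}\Psi$, so there is no contact when $\Lambda$ is large. Letting $\delta'\downarrow\delta$ gives the upper bound. By the mean value theorem it implies
$$w\le C\langle x\rangle^{-N-\alpha}\qquad\text{for }t\le T.\tag{5.1}$$

*Step 2: lower bound.* Let $\eta>0$. By (5.1) there is $R_0\ge1$ such that $\int_{|y|>R_0}w\le\eta$ for all $t\le T$ and all $\delta$. Put
$$\beta=\frac{(m-1)q}\alpha,\quad R=(2\beta+1)R_0,\quad\varrho=(R^2+|x|^2)^{1/2},\quad\phi=(\varepsilon t)^{\frac1{2-m}}\varrho^{-q}.$$
Since $u^\delta\ge\delta$, we have $\phi<u^\delta$ at $t=0$ and near spatial infinity. Suppose there is a first contact $(x,t)$ with $t\le T$. There $\mathbf e=-\beta x/\varrho^2$.

Take $\ell=\varrho/(2\beta+2)$. Then $1+\mathbf e\cdot z\ge1/2$ for $|z|<\ell$. If $y=x+z\in B_{R_0}$, we also have
$$1+\mathbf e\cdot z\ge1-\beta R_0/R\ge\tfrac12,\qquad K(z)\ge c\varrho^{-N-\alpha}.$$

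In the integral $I$ of (3.2), write $u=\phi+(u-\phi)$ for $|z|<\ell$, and $u=\delta+w$ for $|z|>\ell$. Since $w(x)\le\phi(x)$, we obtain
$$I\ge c_1\varrho^{-N-\alpha}\int_{B_{R_0}}(w-\phi)_+-C_1\eta\,\varrho^{-N-\alpha}-C_1\phi(x)\varrho^{-\alpha},$$
where $c_1,C_1$ depend only on $N,s,m$. Also
$$\delta\Delta u\ge-C\phi=-C\varepsilon t\,\phi^{m-1}\varrho^{-N-\alpha},\qquad \phi_t=\tfrac\varepsilon{2-m}\phi^{m-1}\varrho^{-N-\alpha}.$$
As $q>N$, the inequality $\phi_t\ge u_t$ gives
$$c_1(\|u_0\|_1-\eta)-C_1\eta\le o(1)\qquad(\varepsilon\to0),$$
uniformly in $\delta$. This is false if we choose first $\eta$ and then $\varepsilon$ small. ∎

## 6. Critical case. Regularity

For $\alpha=1$, each dyadic scale adds to the velocity an amount comparable to the oscillation of $u$ at that scale. We show that the sum stays bounded when $m<2$. When $m>2$, a bounded velocity leads to a contradiction.

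### 6.1 Proof of Theorem 1.2 a)

Translate the point $(x_0,t_0)$ under study to the origin, and let $r_0=\min\{1,t_0/2\}$. Write $u=u^\delta$ and $M=\|u_0\|_\infty+1$. By Proposition 5.1, $u\ge\lambda>0$ in $B_{r_0}\times[-r_0,0]$. In this set the coefficients $a=u^{m-1}$ and $a'=(m-1)u^{m-2}$ satisfy $c\le a\le C$ and $|a'|\le C$. All constants below are independent of $\delta$ and $j$, and locally uniform in $(x_0,t_0)$.

Put $r_j=4^{-j}r_0$, $\omega_0=M$ and
$$\Lambda_j=\Lambda_*+C_*\sum_{i\le j}\omega_i,\qquad\omega_{j+1}=\Big(1-\frac{c_*}{\Lambda_j}\Big)\omega_j,\qquad Q_j=B_{r_j}\times[-r_j/\Lambda_j,0].$$
We fix $C_*$ and $c_*$ below, and then take $\Lambda_*$ large. We claim that, as long as $\delta\le r_j$, there are nested intervals $I_j$ of length $\omega_j$ with $u(Q_j)\subset I_j$. We start with $I_0=[0,M]$, which contains all values of $u$.

*Step 1: rescaling.* Assume the claim up to $j$, and set
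$$v(x,\tau)=\frac{u(r_jx,r_j\tau/\Lambda_j)-\min I_j}{\omega_j},\qquad-1\le\tau\le0.$$
Since the intervals are nested,
$$\operatorname{dist}(v,[0,1])\le E(x):=((4|x|)^\sigma-1)\mathbf 1_{\{|x|\ge1\}},\qquad 4^{-\sigma}=1-c_*/\Lambda_*.$$
Note that $\sigma\to0$ as $\Lambda_*\to\infty$. Split $\mathcal Gu$ at $|z|=2r_j$. In $B_1$ we get
$$\Lambda_j(v_\tau-\mathbf b\cdot\nabla v)=\frac\delta{r_j}\Delta v+\int(v(x+z)-v(x))\big(a+a'\omega_j\mathbf 1_{\{|z|<2\}}\nabla v\cdot z\big)K\,dz,\tag{6.1}$$
where $\mathbf b=a'\Lambda_j^{-1}\int_{|z|>2r_j}w(r_jx+z)\,zK\,dz$.

Since $zK$ is odd, the annulus $2r_i<|z|<2r_{i-1}$ contributes at most $C\omega_{\max(i-2,0)}$ to this integral. The set $|z|>2r_0$ contributes at most $Cr_0^{-N}\|u_0\|_1$. Thus we can fix $C_*$ so that $|\mathbf b|\le1/4$ for all large $\Lambda_*$.

*Step 2: a barrier.* The form of (6.1) is unchanged under $v\mapsto1-v$. So we may assume that $v\le1/2$ on at least half of $B_1\times[-1,-1/2]$.

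Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$. Choose $c_1>0$ with $\frac12aK(z)\ge c_1$ for $|z|\le2$. Put
$$\mu(\tau)=\int_{B_1}(\tfrac34-v)_+dx,\qquad y(\tau)=c_1\int_{-1}^\tau\mu,\qquad\varepsilon_0=\frac{c_1|B_1|}{64},$$
$$\phi=1+\Lambda_j^{-1}\big(\varepsilon_0(2+\tau)-y(\tau)\chi(|x|+\tau/4)\big).$$

Suppose that $v$ first touches $\phi$ in $\overline B_1\times[-1,0]$ at $(x,\tau)$. Then $\chi>0$ there, so $|x|<3/4$. Because $|\mathbf b|\le1/4$, the left side of (6.1) is at least $\varepsilon_0-c_1\mu$.

On the right side, the first and second space derivatives of $\phi$ are $O(1/\Lambda_*)$. So the weight lies between $a/2$ and $2a$. Moreover, $v\le\phi-(\frac34-v)_+$ in $B_1$, and $v\le\phi+E$ outside $B_1$. The right side is therefore at most
$$\frac C{\Lambda_*}+C\int E(x+z)K\,dz-c_1\mu.$$
The first two terms tend to zero as $\Lambda_*\to\infty$, which is a contradiction for large $\Lambda_*$.

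So $v<\phi$. Since $y\ge4\varepsilon_0$ for $\tau\ge-1/2$, we get $v\le1-2\varepsilon_0/\Lambda_j$ in $B_{1/4}\times[-1/2,0]$. This proves the claim with $c_*=2\varepsilon_0$.

*Step 3: the velocities stay bounded.* By construction,
$$\log\frac{\Lambda_{j+1}}{\Lambda_j}\le\frac{C_*\omega_j}{\Lambda_j}=\frac{C_*}{c_*}(\omega_j-\omega_{j+1}).$$
The sum telescopes, so $\Lambda_j\le\Lambda_0e^{C_*M/c_*}$ for all $j$. Hence $\omega_j$ decays geometrically, and $Q_j$ contains a cylinder of radius $r_j$ and height $cr_j$. Letting $\delta\to0$ gives local Hölder continuity. ∎

### 6.2 A bounded velocity stops the free boundary

The following result also serves in the supercritical case.

**Proposition 6.1.** *Let $m>2$ and $s\ge1/2$. Let $u$ be a weak solution whose support is bounded on bounded time intervals. Then there is no $t_0$ such that $u$ is continuous and $\mathcal Gu$ is locally bounded in $\mathbb R^N\times[t_0,\infty)$.*

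*Proof.* Suppose that such a $t_0$ exists.

*Step 1: the support cannot expand.* Let $R(t)$ be the radius of the smallest closed ball centred at $0$ that contains the support of $u(t)$. This function is lower semicontinuous.

Fix $\lambda>0$ and $t_1\ge t_0$. Since $m>2$, continuity gives $u^{m-2}|\mathcal Gu|\le\lambda$ for $|x|\ge R(t_1)$ and $t$ slightly larger than $t_1$. By Lemma 2.3, $R(t)\le R(t_1)+\lambda(t-t_1)$ for these $t$. With lower semicontinuity, this gives $R(t)\le R(t_0)+\lambda(t-t_0)$ for all $t\ge t_0$. As $\lambda$ is arbitrary, $R(t)\le R:=R(t_0)$.

*Step 2: the support must expand.* The mass is constant and positive. The norm $\|\mathcal Gu(t)\|_{L^2(B_R)}$ is bounded in time, by Lemma 2.2 if $s>1/2$, and by the $L^2$ bound for the Riesz transform if $s=1/2$.

Let $\Gamma$ be an even, locally integrable function with $\nabla\Gamma=-zK/\alpha$. Then $\nabla\Gamma*u=\mathcal Gu$, and $\mathcal E(t)=\frac12\int u\,(\Gamma*u)$ is bounded for $t\ge t_0$. Mollifying $\Gamma$ and using (P), we find
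$$\mathcal E'(t)=-\int u^{m-1}|\mathcal Gu|^2=:-\mathcal D(t).$$
On the other hand, symmetrization gives
$$-\int u\;x\cdot\mathcal Gu=\frac1{2\alpha}\iint u(x)u(y)|x-y|^2K(x-y)\,dx\,dy\ge c>0.$$
The constant is independent of $t$, since $u$ is bounded, has fixed mass and is supported in $\overline B_R$. Splitting the left side at the level $u=h$, we get
$$c\le Ch+Ch^{-(m-1)/2}\mathcal D(t)^{1/2}.$$
For small $h$ this bounds $\mathcal D$ below by a positive constant. This contradicts the boundedness of $\mathcal E$. ∎

### 6.3 Proof of Theorem 1.2 b)

We first check that limit solutions have finite propagation. Let
$$\phi=2\delta e^{\Lambda t}+d^2,\qquad d=(R+\Lambda t-|x|)_+.$$
Take $R$ so large that $d^2>\|u_0\|_\infty+1$ on $B_2\cup\operatorname{supp}u_0^\delta$.

At a first contact with $u^\delta$ we have $|x|\ge2$, $d^2\le\phi\le C$ and $|\mathbf e|=2(m-1)d/\phi$. Apply Lemma 3.2 with $\ell=\min\{1,1/|\mathbf e|\}$. Then $D\le C$, and the integral over $|z|>\ell$ is at most $C+C|\mathbf e|(1+|\log\phi|)$. Since $m>2$,
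$$u_t\le C\delta+C\phi^{m-1}+Cd\,\phi^{m-2}(1+|\log\phi|)\le C(\delta e^{\Lambda t}+d),$$
with $C$ independent of $\Lambda$ and $\delta$. But $\phi_t=2\Lambda(\delta e^{\Lambda t}+d)$, so no contact occurs for large $\Lambda$. In the limit, $u(t)$ vanishes outside $B_{R+\Lambda t}$.

If $u$ were locally Hölder continuous for $t\ge t_0$, then $\mathcal Gu$ would be locally bounded there. Proposition 6.1 excludes this. ∎

## 7. Supercritical case. Limited regularity

### 7.1 Proof of Theorem 1.3 a)

By Lemma 2.2, $\mathcal Gu$ is bounded. Since $m>2$, the flux is at most $Cu$. Lemma 2.3 shows that the support is bounded on bounded time intervals. Proposition 6.1 now applies. ∎

### 7.2 Proof of Theorem 1.3 b)

We freeze the velocity near a steep front and compare the mass function with three linear solutions of the frozen equation.

*Step 1: the data.* Suppose first that $m<2$. For small $\varepsilon$, choose a smooth radial $u_0$ with $0\le u_0\le3$ that equals $\mathbf 1_{B_1}$ for $|r-1|\ge2\varepsilon$, where $r=|x|$. We also require
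$$u_0=1\ \text{ on }[1-\varepsilon,1-\varepsilon^2],\qquad u_0=3\ \text{ on }[1+\varepsilon^2,1+\varepsilon].\tag{7.1}$$
As $\varepsilon\to0$, $\mathcal Gu_0\to\mathcal G\mathbf 1_{B_1}$ uniformly. The outward velocity generated by $\mathbf 1_{B_1}$ on the unit sphere is
$$V_0=\frac1\alpha\int_{B_1}(1-y_1)K(e_1-y)\,dy\in(0,\infty).$$

*Step 2: the frozen equation.* Assume that $u$ is a solution as in the statement and is continuous for $0<t<T$. Let $V$ be the radial component of $-\mathcal Gu$, and put
$$\mathcal M(r,t)=\int_0^ru(\varrho,t)\varrho^{N-1}d\varrho.$$
Then $\mathcal M_r=r^{N-1}u$ and $\mathcal M_t=-r^{N-1}u^{m-1}V$. Near $r=1$, the function $\mathcal M$ is $C^1$ for $t>0$ and Lipschitz up to $t=0$.

Let $F(h)=V_0h^{m-1}$. For $h\in\{1,2,3\}$, the slope $(F(\xi)-F(h))/(\xi-h)$ is a continuous function of $\xi\in[0,4]$. Let $B$ bound these three functions, and put $\tau=\varepsilon/(2B)$, which is less than $T$ for small $\varepsilon$.

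By Lemma 2.2, $V=V_0+o(1)$ in $\Omega=\{|r-1|\le\varepsilon,\ 0<t\le\tau\}$. Hence
$$\mathcal M_t+F(\mathcal M_r)=o(1)\quad\text{in }\Omega.$$
Here and below, $o(\cdot)$ refers to $\varepsilon\to0$ and is uniform over the solutions considered. The functions
$$W_h=\mathcal M(r,t)-\mathcal M(1,0)-h(r-1)+F(h)t,\qquad h=1,2,3,$$
therefore satisfy
$$\partial_tW_h+b_h\,\partial_rW_h=o(1),\qquad b_h=\frac{F(\mathcal M_r)-F(h)}{\mathcal M_r-h}.$$
Each $b_h$ is continuous for $t>0$, and $|b_h|\le B$. By Carathéodory's existence theorem, the equation $\dot r=b_h$ has solutions through any point, forward and backward in time. Along any such solution in $\Omega$, $W_h$ changes by $o(\varepsilon)$.

*Step 3: contradiction.* Follow a curve of $b_2$ forward from $(1,0)$ to a point $P=(r_*,\tau)$. Then $W_2(P)=o(\varepsilon)$.

From $P$, follow curves of $b_1$ and $b_3$ backward to $t=0$. All three curves stay in $|r-1|\le2B\tau=\varepsilon$. In that interval (7.1) gives
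$$\mathcal M(r,0)-\mathcal M(1,0)=\max\{r-1,\,3(r-1)\}+o(\varepsilon).$$
Hence $W_1(P)\ge-o(\varepsilon)$ and $W_3(P)\ge-o(\varepsilon)$. But
$$\frac{W_1(P)+W_3(P)}2-W_2(P)=\frac{\varepsilon}{2B}\Big(\frac{F(1)+F(3)}2-F(2)\Big).$$
The bracket is a negative constant, because $F$ is strictly concave. This is a contradiction for small $\varepsilon$.

If $m>2$, exchange the values $1$ and $3$ in (7.1). The maximum becomes a minimum, so $W_1(P)$ and $W_3(P)$ are at most $o(\varepsilon)$. Now $F$ is strictly convex and the bracket is positive, which is again a contradiction.

By Proposition 3.1, limit solutions with these data are radial and satisfy the required bounds. ∎

## 8. Open problems

1. What is the best exponent in Theorem 1.1? For $m>2$, a formal balance at a moving free boundary suggests $u\approx d^{(1-2s)/(m-1)}$, where $d$ is the distance to it.
2. For $s=1/2$ and $m>2$, Theorem 1.2 excludes Hölder continuity but not continuity. The same formal balance suggests the modulus $|\log d|^{-1/(m-1)}$.
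3. Do the positive results hold for all weak solutions? For $s>1/2$ and $m\ne2$, is there an entropy condition that selects a unique solution when $N\ge2$?

## References

[ADV] N. Alibaud, J. Droniou, J. Vovelle, *Occurrence and non-appearance of shocks in fractal Burgers equations*, J. Hyperbolic Differ. Equ. 4 (2007).

[BCJS] E. N. Barron, P. Cannarsa, R. Jensen, C. Sinestrari, *Regularity of Hamilton–Jacobi equations when forward is backward*, Indiana Univ. Math. J. 48 (1999).

[BIK] P. Biler, C. Imbert, G. Karch, *The nonlocal porous medium equation: Barenblatt profiles and other weak solutions*, Arch. Ration. Mech. Anal. 215 (2015).

[BKM] P. Biler, G. Karch, R. Monneau, *Nonlinear diffusion of dislocation density and self-similar solutions*, Comm. Math. Phys. 294 (2010).

[BV] M. Bonforte, J. L. Vázquez, *Quantitative local and global a priori estimates for fractional nonlinear diffusion equations*, Adv. Math. 250 (2014).

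[CCV] L. Caffarelli, C. H. Chan, A. Vasseur, *Regularity theory for parabolic nonlinear integral operators*, J. Amer. Math. Soc. 24 (2011).

[CE] A. Chodron de Courcel, C. Elbar, *On a repulsion model with Coulomb interaction and nonlinear mobility*, preprint (2025).

[CGV1] J. A. Carrillo, D. Gómez-Castro, J. L. Vázquez, *A fast regularisation of a Newtonian vortex equation*, Ann. Inst. H. Poincaré C 39 (2022).

[CGV2] J. A. Carrillo, D. Gómez-Castro, J. L. Vázquez, *Vortex formation for a non-local interaction model with Newtonian repulsion and superlinear mobility*, Adv. Nonlinear Anal. 11 (2022).

[CSV] L. Caffarelli, F. Soria, J. L. Vázquez, *Regularity of solutions of the fractional porous medium flow*, J. Eur. Math. Soc. 15 (2013).

[CV1] L. Caffarelli, J. L. Vázquez, *Nonlinear porous medium flow with fractional potential pressure*, Arch. Ration. Mech. Anal. 202 (2011).

[CV2] L. Caffarelli, J. L. Vázquez, *Regularity of solutions of the fractional porous medium flow with exponent 1/2*, St. Petersburg Math. J. 27 (2016).

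[DiB] E. DiBenedetto, *Degenerate Parabolic Equations*, Springer, 1993.

[DKSV] M. Dabkowski, A. Kiselev, L. Silvestre, V. Vicol, *Global well-posedness of slightly supercritical active scalar equations*, Anal. PDE 7 (2014).

[ITV] C. Imbert, R. Tarhini, F. Vigneron, *Regularity of solutions of a fractional porous medium equation*, Interfaces Free Bound. 22 (2020).

[KNS] A. Kiselev, F. Nazarov, R. Shterenberg, *Blow up and regularity for fractal Burgers equation*, Dyn. Partial Differ. Equ. 5 (2008).

[LV] M. Llorca, J. L. Vázquez, *The fractional Stefan problem: global regularity of the bounded selfsimilar solution*, arXiv:2512.17725.

[Sil] L. Silvestre, *On the differentiability of the solution to the Hamilton–Jacobi equation with critical fractional diffusion*, Adv. Math. 226 (2011).

[Sim] J. Simon, *Compact sets in the space $L^p(0,T;B)$*, Ann. Mat. Pura Appl. 146 (1987).

[STV1] D. Stan, F. del Teso, J. L. Vázquez, *Finite and infinite speed of propagation for porous medium equations with nonlocal pressure*, J. Differential Equations 260 (2016).

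[STV2] D. Stan, F. del Teso, J. L. Vázquez, *Existence of weak solutions for a general porous medium equation with nonlocal pressure*, Arch. Ration. Mech. Anal. 233 (2019).

[STV3] D. Stan, F. del Teso, J. L. Vázquez, *Transformations of self-similar solutions for porous medium equations of fractional type*, Nonlinear Anal. 119 (2015).
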